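\documentclass[reqno,twoside,final]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{Conj}{Conjecture}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb RP}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\title[Topology of hyperbolic hypersurfaces]{On the topological type of projective
hypersurfaces with nondegenerate second quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a closed connected hypersurface in $\RP^n$ whose second quadratic
form is nondegenerate of signature $(k,l)$. A conjecture of Arnold predicts
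that $B$ lies in $\RP^n$ in the same way as a quadric. We prove that for
$2\le k\le l-2$ the hypersurface is smoothly isotopic to a quadric, with
exceptions in exactly three signatures: $(2,4)$, $(4,8)$ and $(8,16)$. In the
whole of this range the dual hypersurface is embedded. For $k=l$ we construct
such hypersurfaces of arbitrarily complicated topology.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper determines, for most signatures, the topological type of the
hypersurfaces which appear in a conjecture of Arnold \cite{Arnold}. We begin
with the conjecture. Our hypersurfaces are smooth, closed, connected and
embedded.

\begin{Def}
Let $k\le l$ and $k+l=n-1$. A hypersurface of $\RP^n$ or of $\Sp^n$ is
\emph{$(k,l)$-hyperbolic} if at every point its second quadratic form has $k$
squares of one sign and $l$ squares of the other.
\end{Def}

The model is the quadric $x_0^2+\dots+x_k^2=y_0^2+\dots+y_l^2$. It separates the
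subspaces $\{y=0\}$ and $\{x=0\}$, and it meets once every segment joining them.

\begin{Conj}[Arnold; see \cite{KN}]
A $(k,l)$-hyperbolic hypersurface $B\subset\RP^n$ separates two projective
subspaces of dimensions $k$ and $l$, and every line joining these subspaces
meets $B$ in exactly two points.
\end{Conj}

A hypersurface with these properties can be slid along the joining segments
onto a quadric. So the conjecture says in particular that the signature alone
determines the topology of $B$ and of its embedding. This is the statement we
study.

For $k=0$ it is the classical theorem on locally convex hypersurfaces.
Khovanskii and Novikov obtained two results in indefinite signature, each under
an additional hypothesis. In \cite{KNline} they found a line in every
convex-concave body in $\RP^3$. In \cite{KN} they found both subspaces for a
hyperbolic hypersurface of $\R^n$ asymptotic to a quadratic cone. There the
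asymptotic condition is used to show that the Gauss map is injective, which also
determines the topology. Another line of work, due to M\"unzner \cite{Munzner}
and to Grove and Halperin \cite{GH}, describes the cohomology of isoparametric
and Dupin hypersurfaces. It starts from the fact that both sides of such a
hypersurface are disc bundles. Hyperbolicity is an open condition and does not
directly supply such a structure.

Our main result needs no additional hypothesis.

\begin{Thm}\label{thm:main}
Let $2\le k\le l-2$, and let $B\subset\RP^n$ be a $(k,l)$-hyperbolic
hypersurface. Then either
\begin{enumerate}
\item $B$ is smoothly isotopic to the quadric of signature $(k,l)$, or
\item $(k,l)$ is $(2,4)$, $(4,8)$ or $(8,16)$, and the Poincar\'e polynomial of
$B$ modulo $2$ is $1+2t^k+2t^{2k}+t^{3k}$.
\end{enumerate}
The second case occurs in each of the three signatures.
\end{Thm}

The exceptional examples are Cartan's tubes around the complex, quaternionic and
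octonionic projective planes. On the way we prove the projective counterpart of
the injectivity of the Gauss map.

\begin{Thm}\label{thm:dual}
Let $2\le k\le l-2$. No hyperplane is tangent to a $(k,l)$-hyperbolic
hypersurface of $\RP^n$ at two points. Thus the dual hypersurface is embedded
and $(k,l)$-hyperbolic.
\end{Thm}

For $k=l$ the situation is the opposite one: every hypersurface of a Euclidean
space is a direct factor of a hyperbolic hypersurface.

\begin{Thm}\label{thm:example}
Let $1\le r\le k-1$, and suppose that $\R^{2k+2}$ carries $r+1$ anticommuting
symmetric involutions (this is so if $2^r$ divides $2k+2$). There is a closed
connected manifold $\Phi$ such that, for every hypersurface $N\subset\R^{r+1}$,
the product $N\times\Phi$ is diffeomorphic to a $(k,k)$-hyperbolic hypersurface
of $\RP^{2k+1}$.

In particular, for every $k\ge2$ there is a $(k,k)$-hyperbolic hypersurface not
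homeomorphic to a quadric. For every odd $k\ge3$ there are such hypersurfaces
with arbitrarily large first Betti number.
\end{Thm}

We do not treat the signatures with $k=1$ or $l=k+1$. The isotopy in
Theorem~\ref{thm:main} is not claimed to preserve hyperbolicity, and we make no
claim about the existence of the two subspaces.

Here is the plan of the proof. We lift $B$ to the sphere and cut it by all
hemispheres at once. This is a cohomological version of integration with respect
to the Euler characteristic \cite{Viro}, which is used in \cite{KN}; in the
language of \cite{KS} it is the Fourier--Sato transform. A count of Betti numbers
gives Theorem~\ref{thm:dual}. The incidence relation between the sides of the
hypersurface and the sides of its dual then produces modules which are free over
two different cohomology rings. With an argument of Burch \cite{Burch}, this
forces both sides to satisfy Poincar\'e duality. After that a computation in the
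spirit of \cite{Munzner} finds the cohomology.

\section{Preliminaries: hemispheres}
\subsection{Notation}
Until Section~\ref{sec:examples} we assume that $2\le k\le l-2$. Let $\Sp$ be
the unit sphere in $\R^{n+1}$ and let $M\subset\Sp$ be a $(k,l)$-hyperbolic
hypersurface. It cuts $\Sp$ into compact connected domains $U$ and $V$, with
interiors $U^\circ$ and $V^\circ$. Let $\nu$ be the unit normal pointing into
$V$, and let $\II(w)=\ip{d\nu(w)}{w}$. We name the sides so that $\II$ has $l$
positive squares. For a quadric, $U$ is a tube around $\Sp^k$.

The Gauss map $\nu\colon M\to\Sp$ is an immersion. The vector $x$ is a unit
normal to this immersion at $x$, and the corresponding second form is again
$\II$.

Cohomology is taken with coefficients in a field $\F$. We assume that $\F=\F_2$
or that $H^1(M;\F_2)=0$, so all vector bundles on $M$ are orientable over $\F$.
Put $b_i=\dim H^i(U)$ and $g=\sum b_i$. By Alexander duality and the
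Mayer--Vietoris sequence, $U$ and $V$ have no cohomology in degrees $\ge n-1$,
and
\begin{equation}\label{eq:MV}
H^i(M)=H^i(U)\oplus H^i(V),\qquad \dim H^i(V)=b_{n-1-i}\qquad(0<i<n-1).
\end{equation}
Hence $\dim H^*(V)=g$ and $\dim H^*(M)=2g$.

We write $\F_X$ for the constant sheaf on a locally closed set $X$, extended by
zero. We use the Leray--Hirsch theorem for fibre bundles and for proper maps: if
some classes on the total space restrict to a basis on every fibre, then they
form a basis over the cohomology of the base.

\subsection{Double normals}
The next lemma uses the second variation arguments of Frankel \cite{Frankel} and
Lawson \cite{Lawson}.

\begin{Lem}\label{lem:pi}
The domain $V$ meets $-V$ and is simply connected. The map
$\pi_1(M)\to\pi_1(U)$ is onto.
\end{Lem}
\begin{proof}
Let an arc of a great circle of length $t\in(0,\pi)$ join $x,y\in M$ and leave
both ends in the direction $-\nu$. Then $T_xM=T_yM$, and the forms
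$\II_x,\II_y$ are both positive on a subspace of dimension at least $l-k\ge2$.
Move $x$ and $y$ along geodesics of $M$ with the same velocity $w\ne0$ from this
subspace. Then
\begin{equation}\label{eq:var}
\ip xy''=2(1-\cos t)|w|^2+\sin t\,\bigl(\II_x(w)+\II_y(w)\bigr)>0,
\end{equation}
so the arc gets shorter.

If $V$ and $-V$ were disjoint, the same computation would shorten the shortest
arc between them. If $\pi_1(M)\to\pi_1(U)$ were not onto, the universal cover of
$U$ would have disconnected boundary. A shortest path between different boundary
components is a double normal. It is shorter than $\pi$, since it does not pass
a focal point. This again contradicts \eqref{eq:var}.

Now apply Morse theory on the manifold with corners $V\times V$ (see \cite{GM})
to a small generic perturbation of $-\ip xy$. A critical point on a stratum
changes the sublevel set only if the function increases in all inward normal
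directions. In that case it adds a cell whose dimension is its index. Away from
the diagonal, such a point is close to a pair as in \eqref{eq:var} or to a pair
$(x,-x)$. Its index is at least $2$; in the second case one sees this by moving
$x$ alone. So every loop in $V\times V$ is homotopic into a small neighbourhood
of the diagonal, and hence into the diagonal. Taking a loop whose second
component is constant, we get $\pi_1(V)=1$.
\end{proof}

Call $M$ \emph{symmetric} if $U=-U$, and \emph{separated} if
$U\cap-U=\emptyset$. A component $M$ of the preimage of a hyperbolic
hypersurface of $\RP^n$ is of one of these two kinds. Indeed, if $M=-M$, then
$U=-U$ because $k\ne l$. Otherwise $M\cap-M=\emptyset$. A domain cannot lie in
the interior of its antipode, so one of $U,V$ is disjoint from its antipode. By
Lemma~\ref{lem:pi} it is $U$.

\subsection{Crossing a wall}
For $h\in\Sp$ and $X,Y\subset\Sp$ put
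\[
X_h=\{u\in X:\ip uh\ge0\},\qquad I(X,Y)=\{(u,h)\in X\times Y:\ip uh\ge0\}.
\]
The \emph{shadow} of a point $u\in\Sp$ is $M^u=\{x\in M:\ip{\nu(x)}u\ge0\}$.

The critical points of $\ip\cdot h$ on $M$ with critical value zero are the
points where $\nu(x)=\pm h$, and the Hessian there is $\mp\II$. For the function
$\ip{\nu(\cdot)}u$ they are the points $x=\pm u$, with the same Hessian. Morse
theory on manifolds with boundary therefore gives the following.

\begin{Lem}\label{lem:wall}
Let $X$ be $U$, $V$ or $M$, let $\varepsilon>0$ be small, and let $h'$ be close
enough to $h$. The set $X\cap\{\ip\cdot h\ge-\varepsilon\}$ deformation retracts
onto $X_h$. Up to homotopy it is obtained from $X_{h'}$ by attaching one cell
for each of the above critical points $x$ near which the critical value of
$\ip\cdot{h'}$ is negative. The cell has dimension $k$ if $\nu(x)=h$, and
dimension $l$ if $\nu(x)=-h$. For $X=U$ only the $k$-cells are attached, and for
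$X=V$ only the $l$-cells.

In the same sense, for $u'$ close to $u$, the shadow $M^u$ is obtained from
$M^{u'}$ by attaching a $k$-cell if $u\in M$, $u'\in U^\circ$, and an $l$-cell
if $u\in-M$, $u'\in-V^\circ$. \qed
\end{Lem}

\begin{Lem}\label{lem:lef}
For every $h$ we have $H^i(U_h)=0$ for $i>k$ and $H^i(U,U_h)=0$ for $i<k$. The
same holds for $V$, with $l$ in place of $k$.
\end{Lem}
\begin{proof}
The groups $H^i(U_h)$ are the stalks of the Leray sheaves of $I(U,\Sp)\to\Sp$.
For $i>k$ these sheaves are constant, by Lemma~\ref{lem:wall}. The highest
nonzero one would give a class of degree $n+i$ on $I(U,\Sp)\simeq U$, which is
impossible. For $i<k$ the groups $H^i(U,U_h)$ also form constant sheaves. The
lowest nonzero one would give a nonzero class in
$H^i(U\times\Sp,I(U,\Sp))=H^{i-n}(U)=0$. The proof for $V$ is the same.
\end{proof}

\section{The Gauss map is injective}
\subsection{Cohomology of the shadows}
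Let $\HH^i$ be the Leray sheaves of the projection of
$E=\{(u,x):x\in M^u\}$ to $\Sp$. The stalk of $\HH^i$ at $u$ is $H^i(M^u)$.
Since $E$ is a disc bundle over $M$, there is a spectral sequence
\begin{equation}\label{eq:ss}
E_2^{p,i}=H^p(\Sp;\HH^i)\Longrightarrow H^{p+i}(M).
\end{equation}
In the next lemma $M$ need not be symmetric or separated.

\begin{Lem}\label{lem:shadow}
We have $b_k=1$, $\HH^l=\F_{-U}$, and $\HH^i=0$ for $i>l$. The sheaf $\HH^k$
contains $\F_V$, with constant quotient. The other $\HH^i$ are constant, and
$\HH^1$ has rank $b_{k-1}+b_{k+1}$. The constant sheaves in this description
have total rank $g-1$. For $u\notin\pm M$ the restriction
$H^*(M)\to H^*(M^u)$ is onto.
\end{Lem}
\begin{proof}
By Lemma~\ref{lem:wall}, $\HH^i$ is constant unless $i$ is one of the four
distinct numbers $k-1,k,l-1,l$. For $i\le k$ it restricts to local systems
$\HH^i_V$ on $V$ and $\HH^i_U$ on $U^\circ$. Along $M$ there is an exact
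sequence of local systems
\begin{equation}\label{eq:five}
0\to\HH_V^{k-1}\to\HH_U^{k-1}\to\F\to\HH_V^k\to\HH_U^k\to0,
\end{equation}
whose middle term comes from the $k$-cell. By Lemma~\ref{lem:pi} the systems on
$V$ are constant, and the monodromy of a system on $U$ can be read off on $M$.
The middle term maps to $\HH^k_V$ either injectively or by zero. Accordingly,
one of the following holds:
\begin{itemize}
\item[(a)] $\HH^{k-1}$ is constant, and
$0\to\F_V\to\HH^k\to\mathrm{const}\to0$ is exact;
\item[(b)] $\HH^k$ is constant, and
$0\to\mathrm{const}\to\HH^{k-1}\to\F_{U^\circ}\to0$ is exact.
\end{itemize}
The same alternative holds with $l,-U,-V$ in place of $k,V,U$.

In \eqref{eq:ss} the column $p=n$ must die. So the highest nonzero $\HH^i$ has
$H^n(\Sp;\HH^i)=0$. It therefore maps neither onto a nonzero constant sheaf nor
onto $\F_{-V^\circ}$. It follows that (a) holds for $l$, that
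$\HH^l=\F_{-U}$, and that $\HH^i=0$ for $i>l$.

Let $c_i$ be the rank of the constant constituent of $\HH^i$, and let
$c=\sum c_i$. Then $c_0=1$. The group $E_2^{n,i}$ must be killed by the
nonconstant rows. The source in row $l$ is $H^{k+i}(-U)$. In case (a), for
$i<k$, the source in row $k$ is a quotient of $H^{l+i}(V)$. In case (b), for
$i<k-1$, the source in row $k-1$ is a subspace of $H_c^{n-k+i}(U^\circ)$. Both
of these groups have dimension $b_{k-i}$. Finally, $\dim E_2^{n,i}=c_i$, except
that in case (b) we have $\dim E_2^{n,k-1}\ge c_{k-1}+1-b_1$. Taking $i=0$ we
get $b_k\ge1$. For $i>0$ we get
\begin{equation}\label{eq:c}
c_i\le b_{k+i}+b_{k-i}\quad(0<i<k),\qquad c_i\le b_{k+i}\quad(i\ge k),
\end{equation}
and in case (b) the inequality for $i=k-1$ is strict. Thus $c\le g-b_k$, with
strict inequality in case (b).

For $u\notin\pm M$, the exact sequence of the pair $(M,M^u)$ and Lefschetz
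duality give
\begin{equation}\label{eq:lower}
2g\le\dim H^*(M^u)+\dim H^*(M^{-u}),
\end{equation}
with equality only if $H^*(M)\to H^*(M^u)$ is onto. In case (a) the right side
is $2c+2$ for every such $u$. In case (b) it is at most $2c+2$ for $u\in V$.
Hence $c\ge g-1$. So $b_k=1$, $c=g-1$, case (a) holds, and \eqref{eq:c} and
\eqref{eq:lower} are equalities.
\end{proof}

\subsection{Injectivity}
From now on $M$ is symmetric or separated.

\begin{Lem}\label{lem:inj}
The Gauss map $\nu$ is injective.
\end{Lem}
\begin{proof}
We first show that
\begin{equation}\label{eq:two}
\dim H^{k-1}(U_h)=b_{k-1},\quad\dim H^k(U_h)\le1\qquad
\text{for }h\notin\pm\nu(M).
\end{equation}
Let $D=\{\ip\cdot h>0\}\cong\R^n$. The part of $E$ over $D$ projects to $M$, and
the fibres are closed half-spaces of $D$. They have no cohomology with compact
supports. So the spectral sequence $E_2^{p,i}=H_c^p(D;\HH^i)$ converges to zero.
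By Lemma~\ref{lem:shadow}, its only nonzero terms with $p<n$ are
\[
E_2^{p,k}=H^p_c(V\cap D),\qquad E_2^{p,l}=H_c^p(-U\cap D)\cong H^p(U,U_h).
\]

We claim that no differential hits $E^{p,k}$ for $p<n$. Push $M$ slightly into
$V^\circ$ along a vector field tangent to $\partial D$, and call the result
$M_0$. The restriction $H^p_c(V\cap D)\to H_c^p(M_0\cap D)$ is injective.
Indeed, $(V\setminus M_0)\cap D$ consists of a half-open collar and an open
subset of $D$. The first has no cohomology with compact supports, and the
cohomology of the second maps to $H^p_c(V\cap D)$ through $H_c^p(D)=0$. Over
$M_0$ the sheaf $\F_V$ is a direct summand of $\HH^k$. Also, the spectral
sequence over $M_0\cap D$ degenerates, by Lemma~\ref{lem:shadow} and the
Leray--Hirsch theorem. The claim follows by naturality.

Since $l+2<n$, the terms $E^{l+1,k}$ and $E^{k+1,l}$ can now die only by mapping
to $E^{n,1}$. Alexander duality in $D$ gives
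$E_2^{l+1,k}\cong H_{k-1}(U_h)$. Therefore
\[
\dim H^{k-1}(U_h)+\dim H^{k+1}(U,U_h)\le b_{k-1}+b_{k+1}.
\]
By Lemma~\ref{lem:lef}, the map $H^{k-1}(U)\to H^{k-1}(U_h)$ is injective and
the map $H^{k+1}(U,U_h)\to H^{k+1}(U)$ is onto. So both are isomorphisms. Then
$H^k(U)\to H^k(U_h)$ is onto, and \eqref{eq:two} follows.

Suppose now that $\nu(x_1)=\nu(x_2)=h$ with $x_1\ne x_2$. Two points with the
same normal are not antipodal, since $\nu(-x)=-\nu(x)$ in the symmetric case.
We may assume that there is no third such point: it can be removed by a small
perturbation of $M$, which we make antipodally symmetric in the symmetric case.
Two sheets of $\nu(M)$ cross transversally at $h$. By Lemma~\ref{lem:wall}, for
generic $h'$ in two suitable opposite quadrants the numbers
$\dim H^k(U_{h'})-\dim H^{k-1}(U_{h'})$ differ by $2$. This contradicts
\eqref{eq:two}.
\end{proof}

\subsection{The four domains}
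So $M'=\nu(M)$ is a $(k,l)$-hyperbolic hypersurface, and its Gauss map is
$\nu^{-1}$. Let $U',V'$ be its sides, named by the same rule. The sets $M_h$ are
identified with the shadows of $M'$. Put
\[
H=H^*(M),\quad R=H^*(U),\quad T=H^*(V),\quad R'=H^*(U'),\quad T'=H^*(V').
\]
The last four rings have dimension $g$. Let $a$ be a generator of $R^k$.

\begin{Cor}\label{cor:halves}
Restriction induces isomorphisms
\[
H^*(U_h)\cong\begin{cases}R^{\le k},&h\in V',\\R^{<k},&h\notin V',\end{cases}
\qquad
H^*(V_h)\cong\begin{cases}T^{\le l},&h\in-U',\\T^{<l},&h\notin-U'.\end{cases}
\]
The same holds with $M$ and $M'$ interchanged.
\end{Cor}
\begin{proof}
In positive degrees $H^*(M_h)=H^*(U_h)\oplus H^*(V_h)$, by the Mayer--Vietoris
sequence of the hemisphere. For $h\notin\pm M'$ both restrictions are therefore
onto, by Lemma~\ref{lem:shadow} applied to $M'$. Since $\dim R^k=\dim T^l=1$,
Lemma~\ref{lem:lef} leaves only the two listed possibilities for each of them.
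Lemma~\ref{lem:wall} shows which one occurs on which side of the wall, and it
extends the result to $h\in\pm M'$.
\end{proof}

Let $\alpha(t)$ and $\beta(t)$ be the Poincar\'e polynomials of $R^{<k}$ and of
$T'^{<l}$, and put $m=\alpha(1)$. The Leray sheaves of $I(U,\Sp)\to\Sp$ are
constant with stalk $R^i$ for $i<k$, and the sheaf in degree $k$ is $\F_{V'}$.
The spectral sequence converges to $R$, which vanishes in degrees $\ge n-1$. So
the differentials $T'^{l+i}\to H^n(\Sp)\otimes R^i$, $0\le i<k$, are bijective,
and all other terms survive. Hence the Poincar\'e polynomials of $R$ and $T'$
are
\begin{equation}\label{eq:P}
P_R=\alpha+t^k\beta,\qquad P_{T'}=\beta+t^l\alpha .
\end{equation}

Let $Z=H^*(I(U,V'))$. By Corollary~\ref{cor:halves} and the Leray--Hirsch
theorem, $Z$ is free over $T'$ on a basis of $R^{\le k}$. It is also free over
$R$, on a basis of $T'^{\le l}$ in the symmetric case and of $T'^{<l}$ in the
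separated case. Put $\epsilon=1$ in the first case and $\epsilon=0$ in the
second. Then
\begin{equation}\label{eq:main}
(\alpha+t^k)(\beta+t^l\alpha)=(\beta+\epsilon t^l)(\alpha+t^k\beta).
\end{equation}
Setting $t=1$, we find
\begin{equation}\label{eq:g}
g=2m\ \text{ if $M$ is symmetric},\qquad g=2m+1\ \text{ if $M$ is separated}.
\end{equation}

\subsection{End of the proof of Theorem~\ref{thm:dual}}
Let $M$ be a component of the preimage of the hypersurface. By
Lemma~\ref{lem:inj} it remains to consider points with $\nu(x)=-\nu(y)$. If $M$
is symmetric, then $x=-y$, and these are the same point of $\RP^n$. In this case
$M'$ is symmetric too.

Let $M$ be separated. We show that $a^2\ne0$. Put $d=l-k$. Identity
\eqref{eq:main} can be written as
\[
(2\beta-1)^2-t^d(2\alpha+t^k)^2=1-t^{k+l}.
\]
In particular $2\deg\beta<k+l$. With $t=s^2$, the left side is the product of
the two real polynomials
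\[
1\pm s^{k+l}+2\bigl(\beta(s^2)-1\bigr)\pm2s^d\alpha(s^2)
\]
of degree $k+l$. Their roots lie on the unit circle. So reversing the order of
the coefficients preserves the first polynomial and changes the sign of the
second. Hence this reversal interchanges $\beta(s^2)-1$ and $s^d\alpha(s^2)$,
that is, $\beta(t)-1=t^k\alpha(1/t)$. Thus $\deg\beta=k$. By \eqref{eq:P} and
\eqref{eq:main}, both $R$ and $T'$ have top degree $2k$.

The basis of $Z$ over $R$ lies in degrees $\le k$, so
$Z^{2k}\subset R^{\ge k}Z$. If $a^2=0$, then $aR^{\ge k}=0$, and so $a$
annihilates $T'^{2k}$ in $Z$. This is impossible, because $a$ belongs to a basis
of $Z$ over $T'$.

If both $h$ and $-h$ were in $U'^\circ$, the class $a$ would vanish on $U_h$ and
on $U_{-h}$. These sets cover $U$, so $a^2$ would be zero. Hence $U'$ and $-U'$
have disjoint interiors, and $M'$ can meet $-M'$ only tangentially. A tangency
at $\nu(x)=-\nu(y)$ means that $x=\pm y$, and both signs are impossible. So
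$M'\cap-M'=\emptyset$. \qed

\medskip
We have also shown that $M'$ is of the same kind as $M$. From now on everything
proved for $M$ applies to $M'$.

\section{Both sides satisfy Poincar\'e duality}
The aim of this section is to prove that $H$ is a free module over $R$ and over
$T$. The quotient $H/R\cong H^{*+1}(U,M)$ is the linear dual of $R$. So $H$ is
free over $R$ exactly when $R$ is a Poincar\'e duality algebra. The same remark
applies to $T$.

\subsection{Vanishing of Tor}
\begin{Lem}\label{lem:tor}
We have $\Tor_i^R(H,R/R^{\ge k})=0$ for $i>0$. If $M$ is separated, then also
$\Tor_i^R(H,R/R^{>k})=0$ for $i>0$.
\end{Lem}
\begin{proof}
For the first claim put $W=U'^\circ$, $A=R/R^{\ge k}$, $\mu=m$. For the second
put $W=-U'^\circ$, $A=R/R^{>k}$, $\mu=m+1$. Let $C=H^*(W)$ and
\[
Y=H^*(I(U,W))=H^*(I(U^\circ,W)),\qquad Y_M=H^*(I(M,W)).
\]
The set $W$ misses $\pm M'$, and $U^\circ$ misses $\pm M$. So these incidence
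spaces are fibre bundles over $W$, and $I(U^\circ,W)$ is also a bundle over
$U^\circ$. By Corollary~\ref{cor:halves}, $Y$ is free over $C$ with
$Y\otimes_C\F=A$, and $Y$ is free over $R$. Both ranks equal $\mu$, because
$\dim C=\dim R$.

By Lemma~\ref{lem:shadow} for $M'$, the $C$-module $Y_M$ is free and is
generated by $H$. Its rank is $g$ in the symmetric case. In the separated case
it is $g-1$ for the first choice of $W$ and $g+1$ for the second. By
\eqref{eq:g} this rank is always $2\mu$. So the natural map
$H\otimes_RY\to Y_M$ is a surjection between spaces of dimension $2g\mu$, and
hence an isomorphism.

Let $P_\bullet$ be a free resolution of $\F$ over $C$. Then
$Y\otimes_CP_\bullet$ is a free resolution of $A$ over $R$. Its tensor product
with $H$ is $Y_M\otimes_CP_\bullet$, which has no homology in positive degrees.
\end{proof}

\subsection{The side $U$}
\begin{Lem}\label{lem:R}
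$H$ is free over $R$.
\end{Lem}
\begin{proof}
If $M$ is separated, the exact sequence
$0\to\F\to R/R^{>k}\to R/R^{\ge k}\to0$ and Lemma~\ref{lem:tor} give
$\Tor_1^R(H,\F)=0$, which suffices. If $m=1$, the same follows from
$R/R^{\ge k}=\F$.

Let $M$ be symmetric and $m>1$. Let $q<k$ be the least positive degree in $R$,
and choose $0\ne x\in R^q$. Identity \eqref{eq:main} can be written as
\[
t^{l-k}\alpha\,(\alpha-1+t^k)=\beta\,(\beta-1+t^l).
\]
So $\beta-1$ begins in degree $q+l-k>q$. By \eqref{eq:P},
\begin{equation}\label{eq:gap}
R^i=0\qquad\text{for }k<i\le k+q.
\end{equation}

We claim that $a=xy$ for some $y\in R^{k-q}$. Let $J$ be the kernel of the
surjection $R\otimes R'\to H^*(I(U,U'^\circ))$. The target is free over $R$ and
over $R'$, hence so is $J$, and $J\otimes_{R'}\F=R^{\ge k}$. So $J$ begins in
degree $k$, with an element
\[
\rho=a\otimes1+\sum_jy_j\otimes y'_j,
\]
where the $y_j'$ run through a homogeneous basis of $R'^{>0}$. By
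\eqref{eq:gap} we have $J^{k+q}=\rho\,(1\otimes R'^q)$. Hence
$(x\otimes1)\rho=\rho\,(1\otimes x')$ for some $x'\in R'^q$. Here $x'\ne0$,
because $\rho$ belongs to a basis of $J$ over $R$. The components in
$R^k\otimes R'^q$ give
\[
\sum_{\deg y'_j=q}xy_j\otimes y_j'=a\otimes x'\ne0,
\]
and the claim follows.

The rest is Burch's argument \cite{Burch}. Put $\mathfrak a=R^{\ge k}$, so that
$yR^{>0}\subset\mathfrak a$. Let $(F_\bullet,\partial)$ be a minimal free
resolution of $H$ over $R$. By Lemma~\ref{lem:tor}, the complex
$F_\bullet/\mathfrak aF_\bullet$ is exact in positive degrees. Suppose that
$F_1$ has a basis element $e$. Then $ye$ is a cycle modulo $\mathfrak a$, so
$ye=\partial z+v$ with $v\in\mathfrak aF_1$. Next, $\partial(xz)=ae-xv$, so $xz$
is a cycle modulo $\mathfrak a$, and $xz=\partial z'+v'$ with
$v'\in\mathfrak aF_2$. Therefore $ae=xv+\partial v'\in R^{>k}F_1$, which is
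false. So $F_1=0$.
\end{proof}

\subsection{The side $V$}
\begin{Lem}\label{lem:T}
$H$ is free over $T$.
\end{Lem}
\begin{proof}
It is enough to prove the same for $M'$. Let $Z_M=H^*(I(M,V'))$. The classes
which form a basis of $Z$ over $R$ form a basis of $Z_M$ over $H$, by the
Leray--Hirsch theorem. So $Z_M=H\otimes_RZ$. By Lemma~\ref{lem:R} this is a free
$T'$-module.

Consider the projection $I(M,V')\to V'$. A basis $\{e_j\}$ of
$R^{\le k}+T^{<l}\subset H$ restricts to a basis of $H^{<l}(M_h)$ for every
$h\in V'$. The only remaining Leray sheaf is $\F_{V'\cap-U'}$, in degree $l$. So
there is a long exact sequence of $T'$-modules
\[
\cdots\to\bigoplus_jT'e_j\to Z_M\to H^{*-l}(V'\cap-U')\to\cdots.
\]
The $e_j$ are independent modulo $T'^{>0}Z_M$, as one sees on a single fibre.
They are therefore part of a basis of $Z_M$, and $H^*(V'\cap-U')$ is free over
$T'$.

In the symmetric case $V'\cap-U'=M'$, and we are done. In the separated case
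$V'\cap-U'=-U'$. Comparing dimensions, we see that $T'\to H^*(-U')$ is an
isomorphism of rings. So $T'$ is a Poincar\'e duality algebra, by
Lemma~\ref{lem:R} for $M'$.
\end{proof}

\section{The topological type}
\subsection{Cohomology}
\begin{Lem}\label{lem:coh}
If $M$ is symmetric, then $U$ and $V$ have the integral homology of $\Sp^k$ and
$\Sp^l$. If $M$ is separated, then $l=2k$, $k\in\{2,4,8\}$, and the Poincar\'e
polynomial of $M$ modulo $2$ is $1+2t^k+2t^{2k}+t^{3k}$.
\end{Lem}
\begin{proof}
By Lemmas \ref{lem:R} and \ref{lem:T} and by \eqref{eq:MV},
\[
H=R\oplus R\,v_1=T\oplus T\,u_1,\qquad v_1\in T^p,\quad u_1\in R^q,
\]
for some $p,q>0$. Let $u_0=1,u_1,\dots,u_{g-1}$ and $v_0=1,v_1,\dots,v_{g-1}$ be
bases of $R$ and $T$, ordered by degree. Let $u_g=v_g$ be the top class of $H$.
Since $v_1,\dots,v_g$ form a basis of $H/R$, we have
$\deg v_{i+1}=\deg u_i+p$. Likewise $\deg u_{i+1}=\deg v_i+q$. So the degrees of
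the $u_i$ and of the $v_i$ are
\[
0,\ q,\ p+q,\ p+2q,\ \dots\qquad\text{and}\qquad 0,\ p,\ p+q,\ 2p+q,\ \dots
\]
Moreover $\deg u_m=k$ and $\deg u_g=\deg v_g=k+l$.

\emph{The symmetric case.} Here $g=2m$ and $k+l=m(p+q)$. Since $k\ne l$, the
number $m$ is odd and $p-q=l-k$. Suppose that $m\ge3$.

First let $\F=\F_2$. The lists of degrees show that $u_1^2=v_1^2=0$. So the
operators which take the coefficient of $v_1$ in $R\oplus Rv_1$ and the
coefficient of $u_1$ in $T\oplus Tu_1$ are derivations of $H$. Their sum
$\delta$ satisfies
\[
\delta u_i=v_{i-1},\quad\delta v_i=u_{i-1}\quad(0<i<g),\qquad
\delta u_g=u_{g-1}+v_{g-1}.
\]
Hence $\delta^g=0$. But the Leibniz rule gives
$\delta^g(u_2u_{g-2})=\binom g2=m(2m-1)$, which is odd. This contradiction shows
that $m=1$. So $U$ has the cohomology of $\Sp^k$ modulo $2$, and
$H^1(M;\F_2)=0$.

Every field $\F$ is now allowed. If $m\ge3$ over $\F$, then $U$ has reduced
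cohomology in degree $q<k$, but none in degrees $q\pm1$. By the universal
coefficient theorem $H_q(U;\mathbb Z)$ then has positive rank, contrary to the
result modulo $2$. So $m=1$ over every field, which proves the first claim.

\emph{The separated case.} Take $\F=\F_2$. Here $g=2m+1$ is odd, so $p=q$,
$k=mp$ and $l=(m+1)p$. Poincar\'e duality in $R$ and $T$ gives $u_m^2\ne0$ and
$v_m^2\ne0$. Suppose that $m\ge2$.

Let $2\le i\le m$, and let $u_i^2,v_i^2$ be nonzero. Then squaring is injective
on $H^{ip}$. This space contains the nonzero elements $u_{i-1}v_1$ and
$v_{i-1}u_1$, so $u_{i-1}^2$ and $v_{i-1}^2$ are nonzero. By induction
$u_2^2\ne0$, $u_1^2=u_2$ and $v_1^2=v_2$. The product $u_1v_1$ lies neither in
$R$ nor in $T$, so $u_1v_1=u_1^2+v_1^2$. Multiplying by $u_1+v_1$, we get
$u_1^3=v_1^3$. By \eqref{eq:MV} both sides vanish. This contradicts
$u_1^4=u_2^2\ne0$.

So $m=1$, $l=2k$ and $R=\F_2[a]/(a^3)$. By the theorem of Adams \cite{Adams},
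the generator of such a cohomology ring has degree $1$, $2$, $4$ or $8$.
\end{proof}

\subsection{Fundamental groups}
\begin{Lem}\label{lem:sc}
If $M$ is symmetric, then $U$ and $M$ are simply connected.
\end{Lem}
\begin{proof}
We use local systems of vector spaces over $\F_2$, of any dimension. Let $L$ be
one on $U$. We first show that
\begin{equation}\label{eq:loc}
H^*(U,U_h;L)=0\quad(h\in V'),\qquad H^i(U,M;L)=0\quad(i\le l).
\end{equation}
By Corollary~\ref{cor:halves} and Lemma~\ref{lem:coh}, the pairs $(V',V'_u)$
with $u\in U$ are acyclic. Hence $H^*(U\times V',I(U,V');L)=0$. The groups
$H^i(U,U_h;L)$ form local systems on $V'$, and these are constant by
Lemma~\ref{lem:pi}. The lowest nonzero one would survive in the Leray spectral
sequence. This proves the first part of \eqref{eq:loc}.

It follows that $H^*(U\times M',I(U,M');L)=0$. Project this pair to $U$. The
groups $H^*(M',M'_u)$ form two sheaves, $\F_{U^\circ}$ in degree $k$ and $\F_U$
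in degree $k+l$. The terms $H^i(U,M;L)$ of the lower row with $i\le l$ cannot be
killed, so they vanish.

Now let $L$ be a local system on $U\times U$. Put
\[
X=U\times U\times\Sp,\qquad
X_0=\{(u,u',h)\in X:\ip uh\ge0\text{ or }\ip{u'}h\ge0\}.
\]
The fibre of $(X,X_0)$ over $h$ is $(U,U_h)\times(U,U_h)$. By \eqref{eq:loc} and
Lemma~\ref{lem:wall}, it has no cohomology for $h\in V'$, and it has cohomology
only in degree $2k$ for $h\in U'^\circ$. So
$H^i(X,X_0;L)=H^{i-2k}(U',M';L')$ for some local system $L'$. By \eqref{eq:loc}
for $M'$, this group vanishes for $i\le2k+l$, and in particular for $i=n+1$.

The fibre of $X\setminus X_0$ over $(u,u')$ is an open $n$-cell if $u'\ne-u$,
and is empty otherwise. Hence $H^1(U\times U,\Delta;L)=H^{n+1}(X,X_0;L)=0$,
where $\Delta=\{(u,-u)\}$. So every section of $L$ over $\Delta$ extends to
$U\times U$. Taking for $L$ the functions on the cosets of $\pi_1(\Delta)$, we
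see that $\pi_1(\Delta)$ is the whole of $\pi_1(U)\times\pi_1(U)$. But it is the
graph of an automorphism. Therefore $\pi_1(U)=1$.

Finally, write \eqref{eq:five} for the cohomology of the shadows with
coefficients in the regular representation $L$ of $\pi_1(M)$. The middle term
becomes $L$. The other terms are constant, since $U$ and $V$ are simply
connected. So $\pi_1(M)$ acts trivially on a subspace of $L$ and on the quotient
by it, and hence is abelian. Since $H_1(M;\mathbb Z)=0$, it is trivial.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}
Let $M$ be a component of the preimage of $B$. If $M$ is separated, then it is
diffeomorphic to $B$, and Lemma~\ref{lem:coh} gives the second case of the
theorem. Examples are given in \S\ref{ssec:cartan}.

Let $M$ be symmetric. Then $U\simeq\Sp^k$ by Lemmas \ref{lem:coh} and
\ref{lem:sc}. An odd map $\Sp^k\to U$ exists, because $U$ is $(k-1)$-connected.
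Its degree is odd, as in Borsuk's theorem. The antipodal maps of $\Sp^k$ and of
$U$ have the same degree, by the Lefschetz formula. So the degree of our map can
be changed by any even number, and we make it equal to $1$. We obtain a homotopy
equivalence $f\colon\RP^k\to\overline U=U/\pm1\subset\RP^n$.

Since $n\ge2k+3$, we may take $f$ to be an embedding into the interior of
$\overline U$. In $\RP^n$ it is homotopic, and hence isotopic, to the linear
embedding. Remove from $\overline U$ an open tubular neighbourhood of
$f(\RP^k)$. What remains is a cobordism between $B$ and the boundary of the
tube. The cobordism and its two ends have the same fundamental group
$\mathbb Z_2$; for $B$ this follows from Lemma~\ref{lem:sc}. By excision and
duality in the universal cover, it is an $h$-cobordism. The Whitehead group of
$\mathbb Z_2$ vanishes and $n\ge7$, so the cobordism is a product by the
$s$-cobordism theorem \cite{Milnor}. Thus $B$ is isotopic to the boundary of a
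tube around a linear $\RP^k$, which is a quadric. \qed

\section{Examples}\label{sec:examples}
\subsection{The three exceptional signatures}\label{ssec:cartan}
Let $k\in\{2,4,8\}$. Consider the Veronese embedding in $\Sp^{3k+1}$ of the
projective plane over the complex numbers, the quaternions or the octonions.
Cartan \cite{Cartan} showed that the tube of radius $\theta<\pi/3$ around it is
the level set $\{P=\cos3\theta\}$ of a cubic form $P$. Its principal curvatures
are
\[
\cot\theta,\qquad\cot(\theta+\pi/3),\qquad\cot(\theta+2\pi/3),
\]
each of multiplicity $k$. For $\theta<\pi/6$ the tube is $(k,2k)$-hyperbolic.
It is disjoint from its antipode, since $P$ is odd, so it embeds in
$\RP^{3k+1}$. It is simply connected, and the quadric is not.

\subsection{Split signature: proof of Theorem~\ref{thm:example}}
Let $P_0,\dots,P_r$ be anticommuting symmetric involutions of $\R^{2k+2}$. Put
$P_\xi=\sum\xi_iP_i$, so that $P_\xi P_\eta+P_\eta P_\xi=2\ip\xi\eta$. Consider
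the even map
\[
\pi\colon\Sp^{2k+1}\to\R^{r+1},\qquad
\pi(x)=\bigl(\ip{P_0x}x,\dots,\ip{P_rx}x\bigr).
\]
The preimages of the round spheres centred at $0$ are the isoparametric
hypersurfaces of Ferus, Karcher and M\"unzner \cite{FKM}. Radeschi
\cite{Radeschi} used the same map to pull back Riemannian foliations. We show
that the preimage of \emph{every} hypersurface of the open unit ball is
hyperbolic.

The vectors $P_ix$ are orthonormal, and $x$ is not in their span if
$|\pi(x)|<1$. So over the open unit ball $\pi$ is a proper submersion, and hence
a trivial bundle. Write $x=x_++x_-$ along the eigenspaces of $P_0$, both of
which have dimension $k+1$. The fibre $\pi^{-1}(0)$ is given by $|x_+|=|x_-|$
and $x_-\perp P_ix_+$ for $1\le i\le r$. It is an $\Sp^{k-r}$-bundle over
$\Sp^k$, so it is connected. Let $\Phi=\pi^{-1}(0)/\pm1$. Scale $N$ into the
open unit ball. Then $\pi^{-1}(N)/\pm1$ is diffeomorphic to $N\times\Phi$.

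\begin{Lem}
The hypersurface $\pi^{-1}(N)$ is $(k,k)$-hyperbolic.
\end{Lem}
\begin{proof}
Let $c=\pi(x)\in N$. Near $c$ write $N=\{\varphi=0\}$, with
$\xi=\nabla\varphi(c)$ of length $1$. Put $\lambda=\ip\xi c$ and
$Q=P_\xi-\lambda$. Since $|\lambda|<1$, the form $Q$ has signature $(k+1,k+1)$,
and $Q^{-1}=(P_\xi+\lambda)/(1-\lambda^2)$. The vector $x$ is isotropic for $Q$.
The tangent space of $\pi^{-1}(N)$ at $x$ is identified with
$X=(Qx)^\perp/\R x$, and $Q$ has signature $(k,k)$ on $X$. Up to a nonzero
factor, the second quadratic form is
\begin{equation}\label{eq:hess}
2\ip{Qw}w+d^2\varphi\bigl(d\pi(w),d\pi(w)\bigr),\qquad w\in X.
\end{equation}

For $w\in X$ the vector $d\pi(w)$ is orthogonal to $\xi$. For $\eta\perp\xi$ put
$\mu=\ip\eta c$ and $z_\eta=Q^{-1}(P_\eta-\mu)x$. Then $z_\eta\perp Qx$ and
$\ip\eta{d\pi(w)}=2\ip{Qz_\eta}w$. By anticommutation,
\[
(P_\eta-\mu)(P_\xi+\lambda)(P_\eta-\mu)
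=(\mu^2-|\eta|^2)P_\xi+\lambda\bigl(|\eta|^2-2\mu P_\eta+\mu^2\bigr).
\]
The value of this form on $x$ is zero, so $\ip{Qz_\eta}{z_\eta}=0$. Since
$z_\eta$ is linear in $\eta$, these vectors form an isotropic subspace of $X$.

Write the second term of \eqref{eq:hess} as $\ip{QKw}w$, with an operator $K$ on
$X$ which is self-adjoint for $Q$. Then $K$ takes its values in this isotropic
subspace and vanishes on it. So $K^2=0$, and the form $Q(2+sK)$ is nondegenerate
for all real $s$. Hence \eqref{eq:hess} has signature $(k,k)$.
\end{proof}

It remains to exhibit the involutions. Let $\sigma_1,\sigma_2,\sigma_3$ be the
Pauli matrices. On $(\R^2)^{\otimes r}$ take $P_0=\sigma_3^{\otimes r}$ and
$P_i=\sigma_3^{\otimes(i-1)}\otimes\sigma_1\otimes1^{\otimes(r-i)}$, and then
form direct sums. For $r=1$ this works for every $k\ge2$. With $N$ a circle, we
get a hypersurface with infinite fundamental group, which is not homeomorphic to
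a quadric of signature $(k,k)$. For odd $k\ge3$ we may also take $r=2$ and the
three Pauli matrices acting on $\mathbb C^2\otimes\mathbb C^{(k+1)/2}$. Then $N$
can be a surface of any genus. \qed

\end{document}
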